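\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{conj*}{Conjecture}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\diri}[2]{\lambda_{#1}^{(#2)}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Isoperimetric inequalities for polyharmonic eigenvalues]{Sharp isoperimetric inequalities for polyharmonic eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem $(-\Delta)^mu=\lambda(-\Delta)^{m-t}u$ with Dirichlet conditions on open sets of finite measure in $\R^d$. Buoso and Freitas conjectured that, for all $1\le t\le m$, the ball minimises the first eigenvalue at fixed volume. We prove this for all $m$ and $t$ in every dimension $d\ge 6m$, with no assumption on the set or on the sign of the eigenfunction. In low dimensions, where we do not settle the conjecture, we prove two other sharp inequalities for operators of arbitrary order. Among plane sets of given area, the disk is the only maximiser of the sum of the reciprocals of the eigenvalues of $(-\Delta)^m$, for every $m\ge2$. Whenever $2m>d$, the ball maximises the norm of the embedding of $H^m_0$ into $L^\infty$.
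\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $\Omega$ is a nonempty open subset of $\R^d$, $d\ge2$, of finite measure $|\Omega|$, and $m,t$ are integers with $1\le t\le m$. We are concerned with the eigenvalues
$0<\diri{1}{m,t}(\Omega)\le\diri{2}{m,t}(\Omega)\le\cdots$ of the problem
\begin{equation}\label{problem}
\begin{cases}
(-\Delta)^mu=\lambda(-\Delta)^{m-t}u&\text{in }\Omega,\\
u=\partial_\nu u=\dots=\partial_\nu^{m-1}u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
understood weakly in $H^m_0(\Omega)$. As in~\cite{bf}, we write $\diri{k}{m}$ when $t=m$, and denote the unit ball by $\B$ and its measure by $\omega_d$.

The pairs $(m,t)=(1,1)$, $(2,2)$ and $(2,1)$ describe a membrane, a vibrating clamped plate and a buckled clamped plate. That the disk has the least first eigenvalue for its area was conjectured by Rayleigh in the first two cases and by P\'olya and Szeg\H o in the third. In their study of how the spectrum of~\eqref{problem} depends on $m$ and $t$, Buoso and Freitas~\cite{bf} proposed the same statement for the whole family.

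\begin{conj*}[Generalised Rayleigh--Faber--Krahn inequality]
For all $d$, $m$, $t$ and $\Omega$,
\begin{equation}\label{rfk}
|\Omega|^{2t/d}\diri{1}{m,t}(\Omega)\ge\omega_d^{2t/d}\diri{1}{m,t}(\B).
\end{equation}
\end{conj*}

For $m=1$ this is the theorem of Faber and Krahn. For the vibrating plate it was proved by Nadirashvili~\cite{nad} for $d=2$, by Ashbaugh and Benguria~\cite{ab} for $d=2,3$, and recently by Suragan~\cite{sur} and by Dai, Sun and Zhang~\cite{dsz1} for $d=4,5$. The buckling case was obtained for $2\le d\le47$ in~\cite{dsz2}, building on a planar argument announced by Tang and Zhang. These proofs either rearrange a Poisson equation or turn the pair $(u,\nabla u)$ into a trial function for the Laplacian, and are thus tied to $m\le2$. For $m\ge3$ it is known that the ball is a critical domain~\cite{bula} and that an optimal domain exists for $t=m$ and $d\le4m$~\cite{leyl}, but we have found no case of~\eqref{rfk} in the literature.

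Our main result proves the conjecture for every problem in the family, once the dimension is large enough (see Section~\ref{sec:high}).

\begin{thmx}[Optimality of the ball for all orders]\label{thmA}
Let $1\le t\le m$ and $d\ge6m$. Then~\eqref{rfk} holds for every open set $\Omega\subset\R^d$ of finite measure. If equality holds, then $\Omega$ is a ball up to a set of measure zero.
\end{thmx}

The proof uses no rearrangement. We minimise the Rayleigh quotient among functions whose support has prescribed measure, and add up the second variations of a minimiser along the $d$ vector fields which act conformally on each sphere about the centroid of its support. This yields an inequality involving only the angular derivatives of the minimiser. When $t<m$, it says that their Rayleigh quotient for the pair $(m-1,t)$ is too small to be compatible with~\eqref{rfk} for that pair. An induction on $m$, with $t$ fixed, thus shows that minimisers are radial. Spherical shells are then excluded by a separate argument.

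\begin{remark}
Summing second variations over conformal fields is an idea of Lawson and Simons~\cite{ls}, used for harmonic maps by Xin~\cite{xin}. A similar test, combined with a centre of mass condition, replaces rearrangement in the work of Frank and Lieb~\cite{fl}. For the buckling load, Stollenwerk and Wagner~\cite{sw} used the second domain variation to show that a smooth optimal domain with connected boundary is a ball. No regularity of the optimal set is needed here.
\end{remark}

Theorem~\ref{thmA} falls short of the full conjecture, since it says nothing for $d<6m$, and for $d<2m+2$ the leading term of our second variation has the wrong sign. In low dimensions we use complex analysis instead, and obtain sharp inequalities for two other quantities. The first involves the whole spectrum (see Section~\ref{sec:suita}).

\begin{thmx}[Sum of reciprocal eigenvalues in the plane]\label{thmB}
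Let $m\ge2$ and let $\Omega\subset\R^2$ be an open set of finite area. Then
\[
\sum_{k=1}^\infty\frac1{\diri{k}{m}(\Omega)}\le\frac{(|\Omega|/\pi)^m}{4^m\,((m-1)!)^2\,(m-1)(2m-1)},
\]
with equality if and only if $\Omega$ is a disk.
\end{thmx}

For the Laplacian, inequalities of this type go back to Luttinger~\cite{lut} and depend on the positivity of the heat kernel. Theorem~\ref{thmB} seems to be new even for the clamped plate, where the bound is $|\Omega|^2/(48\pi^2)$. By~\cite{bf}, the unit disk satisfies $\diri{1}{m}(\B)\le4^m(m!)^2(2m+1)/(m+1)$. Keeping only the first term of the sum, we obtain~\eqref{rfk} up to a factor which tends to one as the order grows.

\begin{corx}
For $d=2$ and $m\ge2$,
\[
|\Omega|^m\diri{1}{m}(\Omega)>\Bigl(1-\frac1{m^2}\Bigr)\frac{2m-1}{2m+1}\,\pi^m\diri{1}{m}(\B).
\]
\end{corx}

The second quantity is the maximum of the Green function. For $2m>d$ set
\begin{equation}\label{kappa}
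\kappa_{m,d}=\frac1{4^{m-1}\,((m-1)!)^2\,d\,\omega_d\,(2m-d)}.
\end{equation}

\begin{thmx}[Sharp embedding into $L^\infty$]\label{thmD}
Let $2\le d<2m$. Then every $u\in H^m_0(\Omega)$ satisfies
\[
\sup_\Omega u^2\le\kappa_{m,d}\Bigl(\frac{|\Omega|}{\omega_d}\Bigr)^{\frac{2m}d-1}\int_\Omega|D^mu|^2 .
\]
Equality holds when $\Omega$ is a ball and $u$ is its Green function with pole at the centre.
\end{thmx}

The case $m=2$ of Theorem~\ref{thmD} is due to Bucur and Laugesen~\cite{bl}, who use rearrangement. We derive Theorems~\ref{thmB} and~\ref{thmD} from the higher-order Suita inequality of B\l ocki and Zwonek~\cite{bz}.

Section~\ref{sec:gen} deals with the existence of minimisers and with their variations. Theorem~\ref{thmA} is proved in Section~\ref{sec:high}, and Theorems~\ref{thmB} and~\ref{thmD} in Section~\ref{sec:suita}. The estimates we need for radial functions are in Appendix~\ref{app:rad}, and the second variation is computed in Appendix~\ref{app:var}.

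\section{General properties of minimisers}\label{sec:gen}

Functions in Sobolev spaces are real-valued, and elements of $H^m_0(\Omega)$ are extended by zero. We put $n=m-t$ and
\[
\langle u,v\rangle_k=\int_{\R^d}D^ku:D^kv=\int_{\R^d}|\xi|^{2k}\,\hat u\,\overline{\hat v},\qquad\|u\|_k^2=\langle u,u\rangle_k .
\]
By the Cauchy--Schwarz inequality, $\|u\|_k$ is log-convex in $k$. Let $S(u)=\{u\ne0\}$. The weak derivatives of a Sobolev function $v$ vanish almost everywhere outside $S(v)$, so the inequalities of Sobolev and H\"older give
\begin{equation}\label{poinc}
\|v\|_k\le C|S(v)|^{1/d}\|v\|_{k+1},\qquad v\in H^{k+1}(\R^d).
\end{equation}
We study
\begin{equation}\label{Lambda}
\Lambda=\Lambda^{(m,t)}=\inf\biggl\{\Bigl(\frac{|S(u)|}{\omega_d}\Bigr)^{2t/d}\frac{\|u\|_m^2}{\|u\|_n^2}:\ 0\ne u\in H^m(\R^d),\ |S(u)|<\infty\biggr\},
\end{equation}
which is positive by~\eqref{poinc}. The functional is invariant under translations and dilations. We call a minimiser \emph{normalised} if $|S(u)|=\omega_d$.

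Fix a smooth function $0\le\zeta\le1$ which vanishes on $\B$ and equals one outside $2\B$, and set $\zeta_\rho(x)=\zeta(x/\rho)$ for $\rho\ge1$.

\begin{thm}\label{exist}
The infimum in~\eqref{Lambda} is attained.
\end{thm}

\begin{proof}
Take a minimising sequence with $|S(u_j)|=\omega_d$ and $\|u_j\|_n=1$. It is bounded in $H^m$ by~\eqref{poinc}. By log-convexity $\|u_j\|_0$ stays away from zero, and by H\"older's inequality so does $\|u_j\|_{L^p}$ for $p=2+4/d$. By~\cite[Lemma~I.1]{lions}, a sequence which is bounded in $H^1$ and does not tend to zero in this $L^p$ has, after translations, a subsequence with a nonzero weak limit. We may thus assume that $u_j\to u\ne0$ weakly in $H^m$, strongly in $H^{m-1}_{\rm loc}$ and almost everywhere. With $v_j=u_j-u$, we then have
\[
\|v_j\|_m^2\to a=\Lambda-\|u\|_m^2,\qquad\|v_j\|_n^2\to b=1-\|u\|_n^2 .
\]
By Fatou's lemma $|S(u)|\le\omega_d$, and there is $\theta\in(0,1)$ such that $|S(\zeta_\rho u_j)|\le\theta\omega_d$ for all large $\rho$ and $j$. Hence $\|\zeta_\rho u_j\|_m^2\ge\theta^{-2t/d}\Lambda\|\zeta_\rho u_j\|_n^2$. Since $v_j\to0$ in $H^{m-1}_{\rm loc}$,
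\[
\limsup_j\|\zeta_\rho u_j\|_m\le\sqrt a+\|\zeta_\rho u\|_m,\qquad\liminf_j\|\zeta_\rho u_j\|_n\ge\sqrt b-\|\zeta_\rho u\|_n .
\]
Letting $\rho\to\infty$ gives $a\ge\theta^{-2t/d}\Lambda b$. Therefore
\[
\Lambda=\|u\|_m^2+a\ge\Lambda(1-b)+\theta^{-2t/d}\Lambda b ,
\]
so that $b=0$ and $u$ is a minimiser.
\end{proof}

The vector fields we shall use are unbounded, so we need some decay at infinity. For $p\in\mathbb N$ and $0<\varepsilon\le1$ let
\[
\phi(x)=\Bigl(\frac{1+|x|^2}{1+\varepsilon|x|^2}\Bigr)^p .
\]
This function is bounded and radially nondecreasing. It satisfies $|x||\nabla\phi|\le C\phi$ and $|D^k(\phi^{\pm1})|\le C_k\phi^{\pm1}$, with constants independent of $\varepsilon$.

\begin{lem}\label{decay}
If $u$ is a minimiser, then $(1+|x|^2)^pu\in H^m(\R^d)$ for every $p\in\mathbb N$.
\end{lem}

\begin{proof}
We may assume that $u$ is normalised. Comparison with $(1+\tau\phi^2)u$ for small $\tau$ gives $\langle u,\phi^2u\rangle_m=\Lambda\langle u,\phi^2u\rangle_n$. In terms of $v=\phi u$ this reads
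\[
\langle\phi^{-1}v,\phi v\rangle_m=\Lambda\langle\phi^{-1}v,\phi v\rangle_n .
\]
By the Leibniz rule, $\|v\|_m^2\le C\|v\|_{H^m}\|v\|_{H^{m-1}}$, and hence $\|v\|_{H^m}\le C\|v\|_{H^{m-1}}$. Applying~\eqref{poinc} to $\zeta_\rho v$, we get
\[
\|v\|_{H^m}\le C|S(u)\setminus\rho\B|^{1/d}\|v\|_{H^m}+C\|(1-\zeta_\rho)v\|_{H^{m-1}},
\]
with $C$ independent of $\varepsilon$ and $\rho$. Fix $\rho$ so large that the first term on the right can be absorbed. The second is bounded uniformly in $\varepsilon$, and we conclude by letting $\varepsilon\to0$.
\end{proof}

Let $X$ be a smooth, compactly supported vector field with flow $\Phi_\tau$, and set
\[
E_k(\tau)=\|u\circ\Phi_\tau\|_k^2\quad(0\le k\le m),\qquad V(\tau)=|S(u\circ\Phi_\tau)| .
\]
After the substitution $y=\Phi_\tau(x)$, the parameter $\tau$ appears only in smooth coefficients, so these functions are smooth. We denote their derivatives at $\tau=0$ by $E_k'[X]$, $E_k''[X]$, $V'[X]$ and $V''[X]$. Then
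\[
V'[X]=-\int_{S(u)}\dv X,\qquad V''[X]=\int_{S(u)}\dv(X\dv X),
\]
while $E_k'[X]$ and $E_k''[X]$ have the form $\int\sum_{|\alpha|,|\beta|\le k}P_{\alpha\beta}\,\partial^\alpha u\,\partial^\beta u$, where the $P_{\alpha\beta}$ are universal polynomials in $X$ and its derivatives. For fields which are not compactly supported, we take these integrals as definitions.

\begin{thm}\label{stable}
Let $u$ be a normalised minimiser. Then $\int_{S(u)}|x|^p<\infty$ for all $p\in\mathbb N$, and every polynomial vector field $X$ with $\int_{S(u)}\dv X=0$ satisfies
\begin{equation}\label{second}
E_m''[X]-\Lambda E_n''[X]+\frac{2t\,\|u\|_m^2}{d\,\omega_d}\,V''[X]\ge0 .
\end{equation}
\end{thm}

\begin{proof}
For compactly supported $X$, the function $J=\log E_m-\log E_n+\frac{2t}d\log V$ has a minimum at $\tau=0$. Thus $J'[X]=0$ and $J''[X]\ge0$.

Apply the first relation to $(1-\zeta_\rho)\phi x$ and let $\rho\to\infty$. For fixed $\varepsilon$ the divergences of these fields are uniformly bounded, so Lemma~\ref{decay} and dominated convergence give $J'[\phi x]=0$. By the same lemma, $E_m'[\phi x]$ and $E_n'[\phi x]$ are bounded uniformly in $\varepsilon$. Since $\dv(\phi x)\ge d\phi$, so is $\int_{S(u)}\phi$, which proves the first claim.

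Now let $X$ be polynomial. Approximating it by $(1-\zeta_\rho)X$ and using dominated convergence again, we obtain $J'[X]=0$ and $J''[X]\ge0$. If $V'[X]=0$, the first relation says that $E_m'/E_m=E_n'/E_n$. The squares of first derivatives then cancel in $J''[X]$, and~\eqref{second} follows.
\end{proof}

\section{Optimality of the ball in high dimensions}\label{sec:high}

\subsection{An inequality for the angular derivatives}

Consider the vector fields and the rotation generators
\[
X_j=x_jx-|x|^2e_j,\qquad L_{ij}=x_i\partial_j-x_j\partial_i,\qquad1\le i,j\le d,
\]
and write $\|Lu\|_k^2=\sum_{i<j}\|L_{ij}u\|_k^2$. Each $X_j$ is tangent to the spheres centred at the origin.

\begin{thm}\label{angular}
Let $u$ be a normalised minimiser, translated so that $\int_{S(u)}x\,dx=0$. Then
\begin{equation}\label{key}
m(d-2m-2)\|Lu\|_{m-1}^2\le\Lambda\,n(d-2n-2)\|Lu\|_{n-1}^2,
\end{equation}
where the right-hand side is zero if $n=0$.
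\end{thm}

\begin{proof}
The centroid exists by Theorem~\ref{stable}. Since $\dv X_j=(d-1)x_j$, inequality~\eqref{second} applies to each $X_j$. Moreover $\sum_jx_jX_j=0$, so that $\sum_jV''[X_j]=0$. Therefore
\[
\sum_jE_m''[X_j]\ge\Lambda\sum_jE_n''[X_j].
\]
By Lemma~\ref{identity}, $\sum_jE_k''[X_j]=-2k(d-2k-2)\|Lu\|_{k-1}^2$, and~\eqref{key} follows.
\end{proof}

\subsection{Induction on the order of the operator}

We now fix $t$. For an integer $q\ge2$, let $\mu(q)$ be the first radial Dirichlet eigenvalue of $(-\Delta)^t$ in the unit ball of $\R^q$. By~\eqref{shift} below, $\mu(d+2n)$ is the minimum of $\|u\|_m^2/\|u\|_n^2$ over radial functions in $H^m_0(\B)$. In particular,
\begin{equation}\label{upper}
\Lambda^{(m,t)}\le\diri{1}{m,t}(\B)\le\mu(d+2n).
\end{equation}

\begin{lem}\label{ratio}
If $1\le n<m$ and $d\ge6m$, then
\[
n(d-2n-2)\,\mu(d+2n)<m(d-2m-2)\,\mu(d+2n-2).
\]
\end{lem}

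\begin{proof}
We have
\[
\frac{\mu(d+2n)}{\mu(d+2n-2)}\le1+\frac{4t(d+2m-4)}{(d+2n-2)^2},\qquad
\frac{m(d-2m-2)}{n(d-2n-2)}=1+\frac{t(d-2m-2n-2)}{n(d-2n-2)},
\]
where the inequality is Lemma~\ref{ballest}(i). It therefore suffices to show that
\[
4n(d-2n-2)(d+2m-4)<(d-2m-2n-2)(d+2n-2)^2 .
\]
This is the product of the two inequalities
\begin{gather*}
\tfrac14(d+2m-4)<d-4m\le d-2m-2n-2,\\
16n(d-2n-2)=(d+2n-2)^2-(d-6n-2)^2\le(d+2n-2)^2 .\qedhere
\end{gather*}
\end{proof}

\begin{thm}\label{main}
If $d\ge6m$, then $\Lambda^{(m,t)}=\mu(d+2n)$. Moreover, every minimiser $u$ of~\eqref{Lambda} is radial about some point, and $S(u)$ is a ball up to a null set.
\end{thm}

\begin{proof}
We argue by induction on $m\ge t$. Let $u$ be a minimiser, which exists by Theorem~\ref{exist}, normalised and translated as in Theorem~\ref{angular}.

{\bf Step 1: $u$ is radial.} If $n=0$, then~\eqref{key} gives $Lu=0$, because $d>2m+2$. Let $n\ge1$. The functions $L_{ij}u$ belong to $H^{m-1}(\R^d)$ by Lemma~\ref{decay}, and vanish almost everywhere outside $S(u)$. The statement for the pair $(m-1,t)$ therefore gives
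\[
\|Lu\|_{m-1}^2\ge\mu(d+2n-2)\|Lu\|_{n-1}^2 .
\]
Together with~\eqref{key} and~\eqref{upper}, this contradicts Lemma~\ref{ratio} unless $Lu=0$. Hence $u(x)=f(|x|^2)$, with $f\in H^m_{\rm loc}(0,\infty)\subset C^{m-1}(0,\infty)$.

{\bf Step 2: $S(u)$ is a ball or a shell.} The set of $s>0$ at which $(f,f',\dots,f^{(m-1)})\ne0$ is open and differs from $\{f\ne0\}$ by a null set. Its components $I$ are bounded intervals. The functions $u_I=(f\one_I)(|x|^2)$ belong to $H^m(\R^d)$, and $\|u\|_k^2=\sum_I\|u_I\|_k^2$ for $k\le m$. If there were more than one component, each would have $|S(u_I)|<\omega_d$, and thus $\|u_I\|_m^2>\Lambda\|u_I\|_n^2$. Summing over $I$ would give a contradiction. So there is a single component, and after a dilation it is $(a,1)$ with $0\le a<1$.

{\bf Step 3: conclusion.} If $a>0$, then Theorem~\ref{shell} gives $\Lambda>\mu(d+2n)$, contrary to~\eqref{upper}. Hence $a=0$. Thus $S(u)=\B$ up to a null set, and $u$ is a radial element of $H^m_0(\B)$. It follows that $\Lambda\ge\mu(d+2n)$.
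\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{main} and~\eqref{upper}, $\Lambda=\diri{1}{m,t}(\B)$. A first eigenfunction $u$ of $\Omega$ is admissible in~\eqref{Lambda} and has $|S(u)|\le|\Omega|$, which gives~\eqref{rfk}. In case of equality, $u$ is a minimiser and $|S(u)|=|\Omega|$. Then $\Omega$ is a ball up to a null set.
\end{proof}

\section{On an inequality of Suita's}\label{sec:suita}

For a domain $U\subset\C$ of finite area and $x\in U$, let $r_U(x)$ be the inner radius of $U$ at $x$. It is defined by the expansion $\log(r_U(x)/|z-x|)+o(1)$, as $z\to x$, of the harmonic Green function of $U$ with pole $x$. For a disconnected open set we use the component containing $x$. The case $j=0$ of the next result was conjectured by Suita and proved by B\l ocki~\cite{blo}.

\begin{thm}[{B\l ocki and Zwonek~\cite[Theorem~3]{bz}}]\label{suita}
For every integer $j\ge0$ there is a holomorphic function $h$ on $U$ with $h(z)=(z-x)^j+O(|z-x|^{j+1})$ and
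\[
\int_U|h|^2\le\frac\pi{j+1}\,r_U(x)^{2j+2}.
\]
\end{thm}

We shall also use P\'olya's inequality $|K|\le\pi\operatorname{cap}(K)^2$ between the area and the logarithmic capacity of a compact set~\cite[Theorem~5.3.5]{ran}. If $K$ is the image of $\hat\C\setminus U$ under $z\mapsto1/(z-x)$, then $\operatorname{cap}(K)=1/r_U(x)$, and so
\begin{equation}\label{polya}
r_U(x)^{-2}\ge W_U(x):=\frac1\pi\int_{\C\setminus U}\frac{dA(z)}{|z-x|^4}.
\end{equation}
For the unit disk, $K$ is a disk of radius $(1-|x|^2)^{-1}$, and $W_\B(x)=(1-|x|^2)^{-2}$. If $|U|=\pi$ and $|U\setminus(x+\B)|=\pi\beta$, the monotonicity of the kernel gives
\begin{equation}\label{bath}
W_U(x)\ge1+\int_{1-\beta}^1\frac{ds}{s^2}-\int_1^{1+\beta}\frac{ds}{s^2}\ge1+2\beta^2 .
\end{equation}
In particular, by scaling, $\pi r_U(x)^2\le|U|$ for every $U$.

The following lemma is the link with polyharmonic operators. We write $\bar\partial=\frac12(\partial_1+i\partial_2)$.

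\begin{lem}\label{point}
Let $U\subset\C$ be an open set of finite area containing the origin, and let $p\ge1$ be an integer. Then every $u\in C_c^\infty(U)$ satisfies
\[
u(0)^2\le\frac{2\,r_U(0)^p}{\pi p\,((m-1)!)^2}\int_U|\bar\partial^mu|^2\,|z|^{2m-2-p}\,dA .
\]
\end{lem}

\begin{proof}
We may assume that $U$ is connected. The domain $\widetilde U=\{w:w^2\in U\}$ has inner radius $r_U(0)^{1/2}$ at the origin, because its Green function at $w$ is half that of $U$ at $w^2$. Let $h$ be given by Theorem~\ref{suita} on $\widetilde U$, with $x=0$ and $j=p-1$. Replacing $h(w)$ by $\frac12(h(w)+(-1)^{p-1}h(-w))$ does not increase its norm, so we may suppose that $h(w)=w^{p-1}F(w^2)$. Here $F$ is holomorphic on $U$, $F(0)=1$, and
\[
\int_U|F|^2|z|^{p-2}=2\int_{\widetilde U}|h|^2\le\frac{2\pi}p\,r_U(0)^p .
\]
The function $\bar z^{m-1}/(\pi(m-1)!\,z)$ is a fundamental solution of $\bar\partial^m$. Testing it against $Fu$, we find
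\[
u(0)=\frac{(-1)^m}{\pi(m-1)!}\int_U\frac{\bar z^{m-1}}z\,F\,\bar\partial^mu\,dA ,
\]
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

When $2m>d$, point evaluations are continuous on $H^m_0(\Omega)$. The diagonal of the Green function of $(-\Delta)^m$ is then
\begin{equation}\label{diag}
G_\Omega(x,x)=\sup_{0\ne u\in C_c^\infty(\Omega)}\frac{u(x)^2}{\|u\|_m^2}=\sum_{k=1}^\infty\frac{u_k(x)^2}{\diri{k}{m}(\Omega)},
\end{equation}
where the $u_k$ are eigenfunctions, orthonormal in $L^2$. Boggio's formula~\cite[Lemma~2.27]{ggs} gives
\begin{equation}\label{boggio}
G_\B(x,x)=\kappa_{m,d}\,(1-|x|^2)^{2m-d}.
\end{equation}

\subsection{Plane sets}

In the plane, $\|u\|_m^2=4^m\int|\bar\partial^mu|^2$. Lemma~\ref{point} with $p=2m-2$ thus yields the following bound, which by~\eqref{boggio} is an equality at every point of a disk.

\begin{thm}\label{green}
If $d=2$ and $m\ge2$, then $G_\Omega(x,x)\le\kappa_{m,2}\,r_\Omega(x)^{2m-2}$ for all $x\in\Omega$.
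\end{thm}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By scaling, let $|\Omega|=\pi$. By~\eqref{diag}, Theorem~\ref{green} and~\eqref{polya},
\begin{equation}\label{trace}
\sum_{k=1}^\infty\frac1{\diri{k}{m}(\Omega)}\le\kappa_{m,2}\int_\Omega W_\Omega^{1-m}=\pi\kappa_{m,2}\int_0^1w(s)^{1-m}\,ds ,
\end{equation}
where $w\ge1$ is the nondecreasing rearrangement of $W_\Omega$ with respect to the measure $dA/\pi$. For the disk, \eqref{trace} is an equality and $w$ equals $w_0(s)=(1-s)^{-2}$.

Let $A\subset\Omega$ have area $\pi s$, and let $k(z)=\min\{|z|^{-4},M\}$ with $M>0$. The Riesz rearrangement inequality~\cite[Theorem~3.7]{ll} gives
\[
\int_A\int_{\C\setminus\Omega}k(x-z)=\pi s\int_\C k-\int_A\int_\Omega k(x-z)\ge\int_{\sqrt s\,\B}\int_{\C\setminus\B}k(x-z).
\]
Letting $M\to\infty$ and minimising over $A$, we get $\int_0^s(w-w_0)\ge0$ for $0<s<1$. Since $w^{-m}$ is positive and nonincreasing, it follows that $\int_0^sw^{-m}(w-w_0)\ge0$. By strict convexity,
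\[
w_0^{1-m}-w^{1-m}\ge(m-1)\,w^{-m}(w-w_0),
\]
with equality only where $w=w_0$. Therefore
\[
\int_0^1w^{1-m}\le\int_0^1w_0^{1-m}=\frac1{2m-1}.
\]
With~\eqref{trace} and~\eqref{kappa}, this is the stated inequality, and it is an equality for the disk.

Suppose that equality holds. Then $w=w_0$ almost everywhere, so $\inf W_\Omega=1$. By~\eqref{bath}, $\Omega$ is a limit in measure of unit disks, and thus coincides with one up to a null set. Being open, it is contained in that disk, which we take to be $\B$. In particular $G_\Omega(x,x)\le G_\B(x,x)$. If there were a point $x_0\in\B\setminus\Omega$, all functions in $H^m_0(\Omega)$ would vanish there, and Morrey's inequality would give $G_\Omega(x,x)\to0$ as $x\to x_0$. The integral of $G_\Omega(x,x)$ would then be less than that of $G_\B(x,x)$. Hence $\Omega=\B$.
\end{proof}

\subsection{Higher dimensions}

Let $d\ge3$. We identify $\C$ with the span of $e_1$ and $e_2$, and set $u_O(z)=u(Oz)$ for $O\in SO(d)$. Let $dO$ be the Haar probability measure.

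\begin{lem}\label{planes}
Every $u\in C_c^\infty(\R^d)$ satisfies
\[
\frac{4^md\,\omega_d}{2\pi}\int_{SO(d)}\int_\C|\bar\partial^mu_O|^2\,|z|^{d-2}\,dA\,dO\le\|u\|_m^2 .
\]
\end{lem}

\begin{proof}
Let $\mathcal H$ be the space of complex trace-free symmetric $m$-tensors, and let $\sigma(x)$ be the orthogonal projection of $D^mu(x)$ onto $\mathcal H$. By Plancherel's theorem and rotation invariance, $\int|\sigma|^2$ is a constant multiple of $\|u\|_m^2$.

If $\theta,\eta$ are orthonormal, then $(\theta+i\eta)^{\otimes m}\in\mathcal H$. Give $\Sp^{d-1}\cap\theta^\perp$ its uniform probability measure and define
\[
R_\theta:\mathcal H\to L^2(\Sp^{d-1}\cap\theta^\perp),\qquad(R_\theta\sigma)(\eta)=\sigma:(\theta+i\eta)^{\otimes m}.
\]
With $\theta=O(z/|z|)$ and $\eta=O(iz/|z|)$, we have $2^m|\bar\partial^mu_O(z)|=|(R_\theta\sigma(Oz))(\eta)|$. The left-hand side in the statement is therefore $\int_{\R^d}\|R_{x/|x|}\sigma(x)\|^2dx$.

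The operator $R_\theta R_\theta^*$ has kernel $(1+\eta\cdot\eta')^m$. This kernel is nonnegative and rotation invariant, so the constant function belongs to the largest eigenvalue. Hence $R_\theta$ attains its norm, which does not depend on $\theta$, at $R_\theta^*1$. By the uniqueness of zonal harmonics, $R_\theta^*1$ spans the space of tensors in $\mathcal H$ that are invariant under the stabiliser of $\theta$. If $u$ is radial, then $\sigma(x)$ lies in this space for $\theta=x/|x|$.

The left-hand side is thus at most $C\|u\|_m^2$, for a constant $C$ which gives equality for all radial $u$. If $u=f(|x|^2)$, then $\bar\partial^mu_O=z^mf^{(m)}(|z|^2)$, and~\eqref{radial} shows that $C=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
For $d=2$ the inequality follows from Theorem~\ref{green} and $\pi r_\Omega^2\le|\Omega|$. Let $d\ge3$. By density, translation and scaling, it is enough to bound $u(0)^2$ when $u\in C_c^\infty(\Omega)$, $\Omega$ is bounded, $0\in\Omega$ and $|\Omega|=\omega_d$. Let $\pi\rho_O^2$ be the area of the section $\Omega_O=\{z:Oz\in\Omega\}$. Since $|z|^{d-2}$ increases with $|z|$,
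\[
\int\rho_O^d\,dO\le\frac d{2\pi}\int\!\!\int_{\Omega_O}|z|^{d-2}\,dA\,dO=\frac{|\Omega|}{\omega_d}=1 .
\]
With $p=2m-d$, Jensen's inequality then gives $\int\rho_O^{-p}\,dO\ge1$. As $r_{\Omega_O}(0)\le\rho_O$, Lemma~\ref{point} yields
\[
\rho_O^{-p}\,u(0)^2\le\frac2{\pi p\,((m-1)!)^2}\int_\C|\bar\partial^mu_O|^2\,|z|^{d-2}\,dA .
\]
Integrating over $O$ and using Lemma~\ref{planes}, we obtain $u(0)^2\le\kappa_{m,d}\|u\|_m^2$. The equality statement follows from~\eqref{boggio}.
\end{proof}

\appendix

\section{Radial eigenvalues on balls and shells}\label{app:rad}

We identify a radial function $f(|x|^2)$ on $\R^q$ with its profile $f$, and set
\[
I_k^q(f)=4^k\int_0^\infty|f^{(k)}(s)|^2s^{k+q/2-1}\,ds .
\]
For a homogeneous harmonic polynomial $Y$ of degree $\ell$ on $\R^q$ we have
\begin{equation}\label{radial}
\|Yf(|x|^2)\|_k^2=\frac12\,I_k^{q+2\ell}(f)\int_{\Sp^{q-1}}Y^2 .
\end{equation}
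Indeed, let $f\in C_c^\infty([0,\infty))$. The Laplacian acts on the profile of $Yf(|x|^2)$ as it does on radial functions in $\R^{q+2\ell}$, so for each $k$ the general case follows from the case $\ell=0$ in all dimensions. The latter is clear for $k=0$. For $k\ge1$ it follows from the case $\ell=1$ at order $k-1$, since $\partial_jf(|x|^2)=2x_jf'(|x|^2)$. The identity extends to Sobolev spaces by density.

The map $f\mapsto f^{(n)}$ is a bijection of $C_c^\infty([0,1))$, and
\begin{equation}\label{shift}
\frac{I_m^d(f)}{I_n^d(f)}=\frac{I_t^q(g)}{I_0^q(g)},\qquad g=f^{(n)},\quad q=d+2n .
\end{equation}
The radial eigenvalues of~\eqref{problem} in $\B$ are therefore those of $(-\Delta)^t$ in the unit ball of $\R^{d+2n}$. Recall that $\mu(q)$ denotes the first radial eigenvalue of $(-\Delta)^t$ in dimension $q$, and let $\mu_2(q)$ be the second.

\begin{lem}\label{ballest}
For every integer $q\ge2$ the following hold.
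\begin{enumerate}
\item[(i)] $\displaystyle1+\frac{2t}q\le\frac{\mu(q+2)}{\mu(q)}\le1+\frac{4t(q+2t-2)}{q^2}$.
\item[(ii)] $\mu_2(q)\ge\mu(q+4)\ge(1+3t/q)\,\mu(q)$.
\item[(iii)] The eigenvalue $\mu(q)$ has an eigenfunction whose profile $g_1$ is nonnegative and nonincreasing.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g$ be a smooth radial function supported in the unit ball of $\R^q\times\R^2$. Each slice parallel to $\R^q$ is radial and supported in a unit ball. Hence $\int|\xi'|^{2t}|\hat g|^2\ge\mu(q)\|g\|_0^2$, where $\xi'$ is the component of $\xi$ in $\R^q$. The mean of $|\xi'|^{2t}$ over $\Sp^{q+1}$ is $q/(q+2t)$, and the lower bound follows.

The upper bound is the argument of Payne, P\'olya and Weinberger~\cite{ppw}. Let $g$ be a radial eigenfunction for $\mu(q)$ with $\|g\|_0=1$, and let $M=\int|x|^2g^2$. Integration by parts on the Fourier side gives
\[
\sum_j\|x_jg\|_t^2=\langle g,|x|^2g\rangle_t+\frac12\int\bigl(\Delta_\xi|\xi|^{2t}\bigr)|\hat g|^2=\mu(q)M+t(q+2t-2)\|g\|_{t-1}^2 .
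\]
By~\eqref{radial}, the left-hand side is at least $\mu(q+2)M$. Heisenberg's inequality gives $1/M\le4\|g\|_1^2/q^2$, and log-convexity gives $\|g\|_1^2\|g\|_{t-1}^2\le\mu(q)$. The upper bound follows.

(ii) Let $g\in C_c^\infty([0,1))$ satisfy $\int gs^{q/2-1}ds=0$. Then $h(s)=\int_0^1g(\tau s)\tau^{q/2-1}d\tau$ also belongs to $C_c^\infty([0,1))$, and $2g(|x|^2)=\dv(xh(|x|^2))$ in $\R^q$. Since $xh(|x|^2)$ is a gradient, $\|2g\|_k^2=\sum_j\|x_jh\|_{k+1}^2$. By~\eqref{radial}, this says that $I_k^q(g)=I_k^{q+4}(h')$. The Rayleigh quotient is thus at least $\mu(q+4)$ on a subspace of codimension one, which gives the first inequality. The second follows by applying the lower bound in (i) twice.

(iii) The profiles of radial $H^t_0$ functions in the unit ball are exactly the functions
\[
g(s)=\frac1{(t-1)!}\int_s^1(\tau-s)^{t-1}v(\tau)\,d\tau,\qquad v\in L^2\bigl((0,1),s^{t+q/2-1}ds\bigr).
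\]
Replacing $v$ by $|v|$ preserves $I_t^q(g)$ and does not decrease $I_0^q(g)$.
\end{proof}

\begin{remark}
By~\eqref{radial} and~\eqref{shift}, the least eigenvalue of~\eqref{problem} in $\B$ with angular degree $\ell$ is $\mu(d+2n+2\ell)$. Lemma~\ref{ballest} thus shows that $\diri{1}{m,t}(\B)$ is simple for all $m$, $t$ and $d\ge2$. For $t<m$ this was left open in~\cite{bf}.
\end{remark}

\begin{thm}\label{shell}
Let $d\ge6m$, $0<a<1$ and $0\ne f\in H^m_0(a,1)$. Then
\[
(1-a^{d/2})^{2t/d}\,\frac{I_m^d(f)}{I_n^d(f)}>\mu(d+2n).
\]
\end{thm}

\begin{proof}
Put $q=d+2n$, and write the relative volume of the hole as $\delta=a^{d/2}=e^{-y}$. Note that $q\le d+2m\le4d/3$.

{\bf Case $y\le3$.} For $h\in H^1_0(a,1)$ and $\gamma\in\R$, the substitution $h(s)=s^{-\gamma/2}\tilde h(\log s)$ gives
\[
\int_a^1h'^2s^{\gamma}\,ds\ge\int_a^1h'^2s^{\gamma+1}\,ds\ge\frac{\pi^2}{\log^2a}\int_a^1h^2s^{\gamma-1}\,ds .
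\]
Taking $h=f^{(k)}$ and $\gamma=k+d/2$ for $n\le k<m$, we get $I_m^d(f)/I_n^d(f)\ge(\pi d/y)^{2t}$. Since $d\ge6$ and $1-\delta\ge y/(1+y)\ge y/4$,
\[
(1-\delta)^{2/d}\Bigl(\frac{\pi d}y\Bigr)^2\ge\Bigl(\frac y4\Bigr)^{1/3}\frac{\pi^2d^2}{y^2}\ge\Bigl(\frac34\Bigr)^{1/3}\frac{\pi^2d^2}9>\frac89\,d^2 .
\]
On the other hand, the profile $(1-s)_+^m$ has $I_m^d/I_{m-1}^d=\frac12((d+2m)^2-4)<\frac89d^2$. By log-convexity it has $I_m^d/I_n^d<(\frac89d^2)^t$. Hence $\mu(q)<(\frac89d^2)^t$, which settles this case.

{\bf Case $y>3$.} Now $\delta<1/20$. We use the scalar product $(\cdot,\cdot)$ and the norm $\|\cdot\|$ of $L^2((0,1),s^{q/2-1}ds)$. The aim is to bound from below the angle between $g=f^{(n)}$ and the profile $g_1$ of Lemma~\ref{ballest}(iii). Define
\[
\psi=\one_{(0,a)}\quad\text{if }n=0,\qquad\psi(s)=\max\{s,a\}^{-d/2}\quad\text{if }n\ge1 .
\]
Then $(g,\psi)=0$. Indeed, $g$ vanishes on $(0,a)$, and $\int f^{(n)}s^{n-1}ds=0$ if $n\ge1$. We claim that
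\begin{equation}\label{angle}
(\one_{(0,c)},\psi)\ge\sqrt\delta\,\|\one_{(0,c)}\|\,\|\psi\|,\qquad a\le c\le1 .
\end{equation}
For $n=0$ this says that $(a/c)^{d/2}\ge\delta$. For $n\ge1$ write $c=ae^z$. Since $d-2n\ge q/2$,
\begin{gather*}
\|\psi\|^2\le a^{n-d/2}\Bigl(\frac2q+\frac2{d-2n}\Bigr)\le\frac6q\,a^{n-d/2},\qquad\|\one_{(0,c)}\|^2=\frac2q\,a^{q/2}e^{qz/2},\\
(\one_{(0,c)},\psi)=a^n\Bigl(\frac2q+\frac{e^{nz}-1}n\Bigr)\ge a^n\Bigl(\frac2q+ze^{nz/2}\Bigr).
\end{gather*}
With $x=dz/2\in[0,y]$, it follows that
\[
\frac{(\one_{(0,c)},\psi)^2}{\|\one_{(0,c)}\|^2\|\psi\|^2}\ge\frac13\,e^{-x}\Bigl(e^{-nz/2}+\frac{qz}2\Bigr)^2\ge\frac13\,e^{-x}(1+x)^2 .
\]
The last function is log-concave and exceeds $\delta$ at $x=0$ and at $x=y$. This proves~\eqref{angle}.

The function $\tilde g=\min\{g_1,g_1(a)\}$ equals $\int_a^1\one_{(0,c)}|g_1'(c)|\,dc$. By~\eqref{angle} and the triangle inequality, $(\tilde g,\psi)\ge\sqrt\delta\,\|\tilde g\|\|\psi\|$. As $g$ is orthogonal to $\psi$, Bessel's inequality yields
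\[
(g,g_1)^2=(g,\tilde g)^2\le(1-\delta)\|g\|^2\|\tilde g\|^2\le(1-\delta)\|g\|^2\|g_1\|^2 .
\]
Expanding $g$ in radial eigenfunctions and using~\eqref{shift} and Lemma~\ref{ballest}(ii), we obtain
\[
\frac{I_m^d(f)}{I_n^d(f)}\ge(1-\delta)\mu(q)+\delta\mu_2(q)\ge\Bigl(1+\frac{9t\delta}{4d}\Bigr)\mu(q).
\]
Finally, since $2t/d\le1$ and $\delta<1/20$,
\[
(1-\delta)^{-2t/d}\le1+\frac{2t}d\,\frac\delta{1-\delta}<1+\frac{9t\delta}{4d}.\qedhere
\]
\end{proof}

\section{The sum of the second variations}\label{app:var}

\begin{lem}\label{identity}
Let $0\le k\le m$, and suppose that $(1+|x|^2)^pu\in H^m(\R^d)$ for all $p$. Then
\[
\sum_{j=1}^dE_k''[X_j]=-2k(d-2k-2)\,\|Lu\|_{k-1}^2,
\]
where the right-hand side is zero if $k=0$.
\end{lem}

\begin{proof}
Both sides are integrals of quadratic forms, with polynomial coefficients, in the derivatives of $u$ of order at most $k$. By truncation and mollification we may thus assume that $u\in C_c^\infty(\R^d)$. Then
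\[
\tfrac12E_k''[X_j]=\|T_ju\|_k^2+\langle T_j^2u,u\rangle_k,\qquad T_j=X_j\cdot\nabla=\sum_ix_iL_{ji}.
\]
In polar coordinates $(T_1,\dots,T_d)=-|x|\nabla_{\Sp^{d-1}}$. Hence $\sum_jT_j^2=|x|^2\Delta_{\Sp^{d-1}}$, and integration by parts on spheres gives
\begin{equation}\label{parts}
\sum_j\int\bigl(T_jv\,T_ju+v\,T_j^2u\bigr)=0,\qquad v\in C_c^\infty(\R^d).
\end{equation}
With $v=u$, this is the case $k=0$.

Let $k\ge1$. The $L_{ji}$ commute with $\Delta$, and $[(-\Delta)^k,x_i]=-2k(-\Delta)^{k-1}\partial_i$. Thus
\[
(-\Delta)^kT_ju=T_j(-\Delta)^ku-2k\sum_i\partial_i(-\Delta)^{k-1}L_{ji}u .
\]
We multiply by $T_ju$, integrate, sum over $j$ and use~\eqref{parts} with $v=(-\Delta)^ku$. This gives
\[
\frac12\sum_jE_k''[X_j]=2k\sum_{i,j}\langle L_{ji}u,\partial_iT_ju\rangle_{k-1}=2k\sum_{i<j}\langle L_{ji}u,(\partial_iT_j-\partial_jT_i)u\rangle_{k-1}.
\]
From $T_j=x_j(x\cdot\nabla)-|x|^2\partial_j$ we find $\partial_iT_j-\partial_jT_i=(x\cdot\nabla+2)L_{ji}$. Moreover, differentiating $\|w(\rho\,\cdot)\|_{k-1}^2=\rho^{2k-2-d}\|w\|_{k-1}^2$ at $\rho=1$ gives
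\[
\langle w,x\cdot\nabla w\rangle_{k-1}=(k-1-d/2)\|w\|_{k-1}^2 .
\]
Therefore $\frac12\sum_jE_k''[X_j]=2k(k+1-d/2)\|Lu\|_{k-1}^2$, as claimed.
\end{proof}

\end{document}
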